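\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\e{\varepsilon}
\def\dd{\delta}
\renewcommand{\d}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}[section]
\newtheorem{lemma}[remark]{Lemma}
\newtheorem{prop}[remark]{Proposition}
\newtheorem{definition}[remark]{Definition}

\begin{document}

\title{Optimal potentials in Calder\'on's uniqueness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal Lebesgue exponents for the lower order coefficients
in Calder\'on's uniqueness theorem for elliptic operators of any order.
The leading coefficients are Lipschitz, and no curvature is required of
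the characteristic set. The scale invariant exponents are admissible for
all terms of order at most half the order of the operator, and this
remains true across any strongly pseudoconvex surface. For the other
terms there is a second threshold. We determine it, and show by smooth
counterexamples that it is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Let $P$ be an elliptic operator of order $m$ in $\R^n$ with Lipschitz
coefficients, and consider the differential inequality
\begin{equation}\label{ineq}
|Pu| \leq \sum_{j=1}^m V_j\, |\nabla^{m-j} u| .
\end{equation}
Unique continuation holds across a hypersurface $\Gamma$ if every
solution which vanishes on one side of $\Gamma$ vanishes near $\Gamma$.
For bounded potentials $V_j$ the basic results go back to
Calder\'on~\cite{Ca}, who assumed that $P$ has simple characteristics in
the direction conormal to $\Gamma$, and to H\"ormander~\cite{H63}, who
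only required $\Gamma$ to be strongly pseudoconvex. By an example of
Pli\'s~\cite{Pl}, Lipschitz continuity cannot be replaced by H\"older
continuity. Our subject is the other hypothesis: how singular may the
potentials be? Scaling suggests the condition $V_j \in L^{n/j}$.

For real second order operators this is the correct answer.
Jerison-Kenig~\cite{JK} treated the Laplacian with $V_2 \in L^{n/2}$,
and Sogge~\cite{So} allowed smooth variable coefficients. The Carleman
estimates which one would need for $V_1 \in L^n$ are false, see
\cite{BKRS}. Wolff~\cite{Wo} nevertheless reached this exponent, by
choosing the weight according to the solution. Lipschitz coefficients
are studied in \cite{Wo} and in Koch-Tataru~\cite{KT01}. Counterexamples
below the scale invariant exponents are due to
Kenig-Nadirashvili~\cite{KN} and Koch-Tataru~\cite{KT02}. For recent
quantitative versions we refer to \cite{CET} and \cite{MZ}.

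The positive results rely on the curvature of the set
$\{p(x,\xi+i\nabla\phi)=0\}$, which for the Laplacian is a sphere of
codimension two. For operators of higher order this set may have flat
points. Wang~\cite{Wa} obtained the scale invariant exponents for a
restricted class of such operators, and weaker Carleman estimates for
general operators with simple characteristics. Koch and
Tataru~\cite{KT05} developed a theory of dispersive estimates for
principally normal operators, and derived from it $L^q$ Carleman
estimates for elliptic operators of any order with $C^1$ coefficients.
Their exponents depend on the number of nonvanishing curvatures, and
even with the maximal number they do not reach $V_1 \in L^n$ if
$n \geq 3$. That article is our starting point.

Here we drop all curvature assumptions and treat all lower order terms.
We prove that Calder\'on's theorem holds for $V_j \in L^{r_j}$, $r_j>1$,
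as soon as
\[
r_j \geq \max\left\{ \frac nj,\ \frac{2(n-2)(m-1)}{m(2j-1)} \right\},
\]
and that for $n \geq 3$ it fails for every smaller exponent. The
following special cases show what this means.

\begin{itemize}
\item If $m<n$ then unique continuation for $|Pu| \leq V|u|$ with
$V \in L^{n/m}$ holds across every strongly pseudoconvex surface. One
may add all terms of order at most $m/2$, with scale invariant
potentials.
\item If $m=2$ and $n \geq 3$ then unique continuation with
$V_1 \in L^n$, $V_2 \in L^{n/2}$ holds across every surface, also when
the Lipschitz coefficients are complex.
\item If $n \leq 4$ then scaling is the only obstruction in
Calder\'on's theorem, whatever the order of the operator.
\item If $n \geq 7$ then unique continuation across $\{x_1=0\}$ for
\[
|(\d_1^4+\dots+\d_n^4)u| \leq V |\nabla^3 u|
\]
holds for all $V \in L^r$ if and only if $r \geq \frac32(n-2)$. In
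particular it fails for $V \in L^n$.
\end{itemize}

The proof uses neither restriction theorems nor oscillatory integrals.
Wolff's lemma provides weights for which the right hand side of the
equation is concentrated, with exponential tails, on a convex set. Its
Fourier transform then extends holomorphically over a dual box $B$. This
allows us to divide by the maximum of the symbol over $\xi+B$, rather
than by its value at $\xi$. The main new ingredient is an estimate for
the volume of the set where this maximum is small, Lemma~\ref{sublevel}.
It holds for all elliptic polynomials of principal type, and it takes
the place of curvature. The counterexamples show that the boxes for
which it is sharp really occur.

The article is organized as follows. Section~\ref{results} contains the
assumptions and the two main theorems. In Section~\ref{constant} we
prove a weighted $L^2 \to L^q$ estimate for constant coefficient
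operators. In Section~\ref{carleman} we transfer it to Lipschitz
coefficients; as in \cite{KT05}, the $L^2$ Carleman estimate is used to
localize on the $\tau^{-1/2}$ scale. Section~\ref{ucp} combines the
result with Wolff's lemma. The counterexamples are constructed in
Section~\ref{counter}.

\section{The main results}\label{results}

We work near the origin in $\R^n$, $n \geq 2$, with an elliptic operator
\[
P = \sum_{|\alpha|=m} a_\alpha(x) D^\alpha, \qquad D=-i\d,
\]
whose coefficients are complex valued Lipschitz functions. Its symbol
is $p$. For a smooth real function $\phi$ we set
$p_\phi(x,\xi) = p(x,\xi+i\nabla\phi(x))$. With the convention
$\{f,g\} = f_\xi \cdot g_x - f_x \cdot g_\xi$ we have for almost every $x$
\begin{equation}\label{bracket}
\{\Re p_\phi, \Im p_\phi\} = \phi''(p_\xi,\bar p_\xi)
+ \Im (\bar p_\xi \cdot p_x),
\end{equation}
where the derivatives of $p$ are taken at $(x,\xi+i\nabla\phi(x))$.

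Let $\Gamma = \{\psi=0\}$, where $\psi$ is smooth, $\psi(0)=0$ and
$N=\nabla\psi(0) \neq 0$. Our standing assumption is

\medskip
{\bf (A1)} $\Gamma$ is strongly pseudoconvex, i.e. there are $c,C>0$ so
that for almost every $x$ near $0$ and all $\xi \in \R^n$
\[
\{\Re p_\psi,\Im p_\psi\} + C\left(|p_\psi|^2 + |\{p_\psi,\psi\}|^2\right)
\geq c \langle \xi\rangle^{2m}.
\]

For $C^1$ coefficients this is equivalent to the usual requirement that
the bracket be positive where $x=0$ and $p_\psi = \{p_\psi,\psi\}=0$. By
\eqref{bracket} and continuity, {\bf (A1)} implies that
$\nabla_\xi p_\psi \neq 0$ on the characteristic set
\[
\Sigma = \{\xi \in \R^n;\ p_\psi(0,\xi)=0\}.
\]
The exponents improve under the following condition.

\medskip
{\bf (A2)} The characteristic sets of the real and imaginary parts are
transversal, i.e.
$d_\xi \Re p_\psi \wedge d_\xi \Im p_\psi \neq 0$ on $\Sigma$.
\medskip

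We set $d=2$ if {\bf (A2)} holds and $d=1$ otherwise. In both cases the
map $p_\psi(0,\cdot):\R^n \to \R^2$ has rank at least $d$ on $\Sigma$.

\begin{definition}
$P$ has simple characteristics in the direction $N$ if the polynomial
$z \mapsto p(0,\xi+zN)$ has simple roots for each real $\xi$ which is not
parallel to $N$.
\end{definition}

This is Calder\'on's hypothesis, and it implies both {\bf (A1)} and
{\bf (A2)}. Indeed, it says that $\{p_\psi,\psi\} = N\cdot p_\xi \neq 0$
on $\Sigma$, so {\bf (A1)} holds with a large $C$. If at a point of
$\Sigma$ the vector $p_\xi$ were a complex multiple of a real vector,
then Euler's identity $(\xi+iN)\cdot p_\xi=0$ would give
$N \cdot p_\xi=0$. Hence {\bf (A2)} holds as well.

\begin{theorem}\label{tmain}
Assume {\bf (A1)}. Let $V_j \in L^{r_j}$ near $0$, where $r_j>1$ and
\begin{equation}\label{rj}
r_j \geq \max\left\{ \frac nj,\ \frac{2(n-d)(m-1)}{m(2j-1)} \right\},
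\qquad j=1,\dots,m.
\end{equation}
Suppose that near $0$ the function $u$ belongs to $W^{m,s}$ for some
$s>1$, satisfies \eqref{ineq} almost everywhere, and vanishes in
$\{\psi>0\}$. Then $u=0$ near $0$.
\end{theorem}

It is convenient to introduce the exponents $\kappa>2$ and $q$ by
\begin{equation}\label{kappa}
\kappa = 2d + \frac{2(n-d)}{m}, \qquad \frac1q = \frac12-\frac1\kappa .
\end{equation}
Then \eqref{rj} takes the form
\begin{equation}\label{rj2}
j r_j \geq n, \qquad (2j-1) r_j \geq 2n-\kappa .
\end{equation}
The scale invariant exponent $r_j=n/j$ satisfies these inequalities
exactly when $n/j \leq \kappa$. This is always the case if $j \geq m/2$,
and under {\bf (A2)} also if $j \geq n/4$.

The second theorem shows that for simple characteristics the result
cannot be improved. Recall that in dimension $n \geq 3$ all elliptic
operators have even order.

\begin{theorem}\label{tsharp}
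Let $n \geq 3$, let $m$ be even, $1 \leq j \leq m$, and
\[
1 \leq r < \max\left\{ \frac nj,\ \frac{2(n-2)(m-1)}{m(2j-1)} \right\}.
\]
Then there are an elliptic operator $P$ of order $m$ with real constant
coefficients and simple characteristics in the direction $e_1$, a
potential $V \in L^r$ and a smooth complex valued function $u$, defined
near $0$, so that
\[
|Pu| \leq V |\nabla^{m-j}u|, \qquad 0 \in \supp u \subset \{x_1 \geq 0\}.
\]
If the second number in the maximum is larger than the first, one can
take $P = \d_1^m+\dots+\d_n^m$.
\end{theorem}

We do not claim that the second bound in \eqref{rj} is optimal when
{\bf (A2)} fails. The endpoint $r_j=1$, which is relevant only for
$j \geq n$, is not considered here.

\section{The constant coefficient case}\label{constant}

Fix $C_0$. We call a polynomial $a$ of degree $m$ in $\R^n$
\emph{admissible} if its coefficients are bounded by $C_0$, its leading
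part satisfies $|a_m(\xi)| \geq C_0^{-1}|\xi|^m$, and the $d$-th singular
value of the differential of $a:\R^n\to\R^2$ is at least $C_0^{-1}$
wherever $|a| \leq C_0^{-1}$. In this section all constants depend only
on $n$, $m$ and $C_0$.

Given a point $x_*$ and mutually orthogonal vectors $b_1,\dots,b_n$ with
$0<|b_i|\leq 1$, we set
\begin{equation}\label{rho}
\rho(x) = \sum_{i=1}^n \cosh \big(b_i\cdot(x-x_*)\big), \qquad
[b] = \prod_{i=1}^n |b_i| .
\end{equation}

\begin{prop}\label{pconst}
If $a$ is admissible then
\[
[b]^{1/\kappa} \|v\|_{L^q} \lesssim \|\rho\, a(D) v\|_{L^2},
\qquad v \in C_0^\infty(\R^n).
\]
\end{prop}

After a translation and a rotation we may assume that $x_*=0$ and
$b_i = n\beta_i e_i$ with $0<\beta_1 \leq \dots \leq \beta_n$. Let
\[
B = \prod_{i=1}^n [-\beta_i,\beta_i], \qquad
\tilde a(\xi) = \sup_{\eta \in B} |a(\xi+\eta)| .
\]
The proposition rests on two lemmas. The first is an anisotropic form of
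the classical division estimate of Malgrange and H\"ormander, see
\cite[Chapter III]{H63}.

\begin{lemma}\label{division}
For $v \in C_0^\infty(\R^n)$ we have
$\|\tilde a\, \hat v\|_{L^2} \lesssim \|\rho\, a(D) v\|_{L^2}$.
\end{lemma}

\begin{lemma}\label{sublevel}
If $a$ is admissible then
\[
|B|\, \big|\{\xi;\ \tilde a(\xi) \leq \dd\}\big| \lesssim \dd^\kappa,
\qquad \dd>0 .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{pconst}]
We use H\"ormander's multiplier theorem \cite[Theorem 1.11]{H60}: if
$|\{|f|>\lambda\}| \leq (A/\lambda)^\kappa$ for all $\lambda>0$, and $q$
is as in \eqref{kappa}, then $\|f(D)\|_{L^2\to L^q} \lesssim A$. By
Lemma~\ref{sublevel} this applies to $f=1/\tilde a$ with
$A \approx [b]^{-1/\kappa}$. It remains to use Lemma~\ref{division}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{division}]
Let $\Omega$ be the unit polydisc in $\C^n$. For an entire function $F$
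and a polynomial $Q$ of degree at most $m$ we claim that
\begin{equation}\label{malg}
|F(0)| \sup_\Omega |Q| \lesssim \|QF\|_{L^2(\Omega)}.
\end{equation}
Normalize $\sup_\Omega|Q|=1$ and choose $z_0 \in \frac14\Omega$ with
$|Q(z_0)|\gtrsim 1$. The polynomial $\lambda \mapsto Q(\lambda z_0)$ has
at most $m$ roots, so some circle $|\lambda|=R$ with $1\leq R\leq 2$ is
at distance $\gtrsim 1$ from all of them. Then $|Q| \gtrsim 1$ on the
curve $\{\lambda z_0;\ |\lambda|=R\}$, and hence in a neighbourhood of it
of fixed size. The maximum principle bounds $|F(0)|$ by the maximum of
$|F|$ on this curve, and the mean value inequality gives \eqref{malg}.

We apply \eqref{malg} to $Q(z) = a(\xi+\beta z)$ and
$F(z)=\hat v(\xi+\beta z)$, where
$\beta z = (\beta_1z_1,\dots,\beta_nz_n)$. Then we square and integrate
in $\xi$. By Plancherel's theorem,
\[
\|\tilde a\,\hat v\|_{L^2}^2 \lesssim
\int_\Omega \|e^{x\cdot \Im \beta z} a(D) v\|_{L^2}^2\, dz .
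\]
Finally $e^{x \cdot\Im \beta z} \leq \exp \max_i |b_i\cdot x| \leq 2\rho(x)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{sublevel}]
Let $S = \{\tilde a \leq \dd\}$. If $\dd \geq C_0^{-1}$ then ellipticity
gives $|S| \lesssim \dd^{n/m}\lesssim \dd^\kappa$. Assume from now on
that $\dd<C_0^{-1}$, so that $S$ lies in a fixed ball. Keeping $S$
unchanged, we enlarge $B$ by replacing $\beta_i$ with
$\max\{\beta_i,\dd\}$. We still have $|a| \lesssim \dd$ on $S+B$. Since
$a$ is a polynomial, the same holds on $S+CB$ for any fixed $C$, and
\begin{equation}\label{markov}
|\d_i a| \lesssim \dd/\beta_i \qquad \text{on } S .
\end{equation}

{\em Step 1: chords.} Let $\xi$ and $\xi+Le$ belong to $S$, where
$|e|=1$ and $L>0$, and let $\beta>0$ be such that $\beta e \in CB$. We
claim that
\begin{equation}\label{chord}
\beta L \lesssim \dd^{2/m}.
\end{equation}
Write $a(\xi+te) = a_m(e)\prod_{l=1}^m(t-t_l)$. Some point of
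$[-\beta,\beta]$ is at distance $\gtrsim \beta$ from all the roots, and
there $|t-t_l| \gtrsim \beta+|t_l|$. Hence
$\prod(\beta+|t_l|) \lesssim \dd$. In the same way
$\prod(\beta+|L-t_l|) \lesssim \dd$. We multiply these inequalities and
use $(\beta+|t_l|)(\beta+|L-t_l|) \geq \beta L$ to obtain \eqref{chord}.

{\em Step 2: the transversal directions.} Let $h = (\Re a,\Im a)$ if
$d=2$, and let $h$ be one of $\Re a$, $\Im a$ if $d=1$. By admissibility
$S$ is covered by boundedly many sets of the form
\[
S' = \{\xi \in S;\ |\det \d_{\xi_I} h(\xi)| \geq c\},
\qquad I \subset \{1,\dots,n\}, \quad |I|=d .
\]
Fix a nonempty one. By \eqref{markov} we have $\beta_i \approx \dd$ for
$i \in I$. Let $J$ be the complement of $I$. On $S'$ the map
$\xi \mapsto (h(\xi),\xi_J)$ has Jacobian at least $c$ in absolute
value, and by B\'ezout's theorem it is at most $m^d$ to one. As
$|h| \leq \dd$ on $S$, it follows that
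\[
|S'| \lesssim \dd^d \sup_y |Z_y|,
\]
where $Z_y$ is the projection of $S' \cap\{h=y\}$ to the variables
$\xi_J$. Since $|B| \approx \dd^d \prod_{i\in J} \beta_i$, it remains to
show that
\begin{equation}\label{zy}
|Z_y| \lesssim \prod_{i \in J} \frac{\dd^{2/m}}{\beta_i}.
\end{equation}

{\em Step 3: the remaining directions.} Let $i \in J$. Let $Y$ be the
subset of $S'\cap\{h=y\}$ obtained by fixing the values of the $\xi_l$
with $l \in J$, $l<i$. By Fubini's theorem, \eqref{zy} follows if the
projection of each such $Y$ to the $\xi_i$ axis has measure
$\lesssim \dd^{2/m}/\beta_i$.

The sets $Y$ are members of a semialgebraic family which depends only on
$n$ and $m$. We use definable choice, the $C^1$ monotonicity theorem and
uniform finiteness, see \cite{vdD}. They show that, up to finitely many
points, the projection of $Y$ is a union of $O(1)$ intervals, over each
of which there is a $C^1$ curve $\gamma(t) \in Y$ with $\gamma_i(t)=t$
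and with monotone coordinates. Take two points $\xi=\gamma(t)$ and
$\xi+Le=\gamma(t')$ on such a curve, $|e|=1$. By monotonicity the arc
between them has length at most $\sqrt n L$. Differentiating
$h(\gamma)=y$ and using \eqref{markov} we find
\[
|\gamma_I'| \lesssim \sum_{l \in J,\ l\geq i} \frac{\dd}{\beta_l}|\gamma_l'|
\lesssim \frac{\dd}{\beta_i}|\gamma'| .
\]
Hence the components of $e$ with index in $I$ are $O(\dd/\beta_i)$. Those
with index $l \in J$, $l<i$ vanish, and for the other indices
$\beta_l\geq\beta_i$. Thus $\beta_i e \in CB$, and \eqref{chord} gives
$|t-t'| \leq L \lesssim \dd^{2/m}/\beta_i$. This bounds the length of
each interval and proves \eqref{zy}.
\end{proof}

\section{The Carleman estimates}\label{carleman}

Assume {\bf (A1)} and, with the constant $C$ appearing there, set
\[
\phi = \psi + \frac C2 \psi^2 - \e_0|x|^2 .
\]
Then $\nabla\phi(0)=N$ and
$\phi''(0) = \psi''(0) + C N\otimes N - 2\e_0 I$. We choose first $\e_0$,
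and then $R$ and $\e_1$, sufficiently small. By \eqref{bracket} and
compactness we can arrange the following, for $|x| \leq 2R$,
$|k|\leq 2\e_1$ and $\phi_k = \phi+k\cdot x$. The polynomials
$p_{\phi_k}(x,\cdot)$ are admissible with a common $C_0$; for almost
every $x$,
\begin{equation}\label{pc}
\{\Re p_{\phi_k},\Im p_{\phi_k}\} + C|p_{\phi_k}|^2
\geq \frac c2 \langle\xi\rangle^{2m};
\end{equation}
and
\begin{equation}\label{touch}
\phi(x) \leq -\e_0|x|^2 \qquad \text{if } \psi(x) \leq 0 .
\end{equation}

We rescale so that the frequency $\tau$ becomes $1$. Thus we set
\[
P^\tau = \sum_{|\alpha|=m} a_\alpha(x/\tau)D^\alpha, \qquad
\Phi_k(x) = \tau\phi(x/\tau) + k\cdot x, \qquad
P_k = e^{\Phi_k}P^\tau e^{-\Phi_k}.
\]
The next lemma is H\"ormander's $L^2$ Carleman estimate
\cite[Chapter VIII]{H63}. We recall the proof, since we need it for
Lipschitz coefficients and uniformly in $k$.

\begin{lemma}\label{l2}
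For large $\tau$, $|k| \leq 2\e_1$ and $z \in C_0^\infty(B(0,R\tau))$ we
have
\[
\tau^{-1/2}\|z\|_{H^m} \lesssim \|P_k z\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $\theta>0$ be small. Let $p^\flat$ be obtained by mollifying the
coefficients of $p$ on the $\theta\tau^{-1/2}$ scale with a nonnegative
kernel, and set $a(x,\xi) = p^\flat_{\phi_k}(x/\tau,\xi)$. The
derivatives of order $l \geq 1$ of the coefficients of $a$ are
$O_\theta(\tau^{-(l+1)/2})$. Hence the Weyl operator $a^w$ differs from
$P_k$ by a differential operator of order $m$ with coefficients
$O(\theta\tau^{-1/2})+O_\theta(\tau^{-1})$. With $A_1 = (\Re a)^w$ and
$A_2 = (\Im a)^w$ we have, for $\tau \geq C$,
\[
\tau\|a^w z\|_{L^2}^2 \geq
\big\langle (CA_1^2+CA_2^2+i\tau[A_1,A_2])z,z\big\rangle .
\]
The operator on the right is a differential operator with symbol
\[
C|a|^2+\tau\{\Re a,\Im a\}+O_\theta(\tau^{-1/2})\langle\xi\rangle^{2m},
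\]
and the derivatives of its coefficients are $O_\theta(\tau^{-1/2})$. The
expression \eqref{bracket} is affine in $\nabla a_\alpha$, with
continuous coefficients. Averaging \eqref{pc} therefore shows that this
symbol is at least $\frac c3\langle\xi\rangle^{2m}$ for large $\tau$. By
G\aa rding's inequality,
$\tau\|a^wz\|_{L^2}^2 \geq \frac c4\|z\|_{H^m}^2$ for
$\tau \geq \tau(\theta)$. The constant does not depend on $\theta$, so
for small $\theta$ we can replace $a^w$ by $P_k$.
\end{proof}

\begin{theorem}\label{tcarl}
Let $\rho$ and $[b]$ be as in \eqref{rho}, with $|b_i| \leq \e_1$, and let
$|k| \leq \e_1$. For $\tau\geq\tau_0$ and $v \in C_0^\infty(B(0,R\tau))$
we have
\[
\tau^{-1/2}\|\rho\, e^{\Phi_k}v\|_{L^2}
+ [b]^{1/\kappa}\|e^{\Phi_k}v\|_{L^q}
\lesssim \|\rho\, e^{\Phi_k}P^\tau v\|_{L^2}.
\]
Neither $\tau_0$ nor the implicit constant depends on $k$, $b_i$ or $x_*$.
\end{theorem}

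\begin{proof}
Set $z = e^{\Phi_k}v$. We apply Lemma~\ref{l2}, with $k$ replaced by
$k\pm b_i$, to $e^{\pm b_i\cdot(x-x_*)}z$. Adding the results gives
\begin{equation}\label{l2rho}
\tau^{-1/2}\sum_{|\alpha|\leq m}\|\rho\, \d^\alpha z\|_{L^2}
\lesssim \|\rho\, P_k z\|_{L^2}.
\end{equation}
This contains the $L^2$ part of the theorem. Next let $\chi_l$ be a
partition of unity on the $\tau^{1/2}$ scale, subordinate to boundedly
overlapping balls $B(x_l,\tau^{1/2})$ which cover $B(0,R\tau)$. In such a
ball the coefficients of $P_k$ differ by $O(\tau^{-1/2})$ from those of
the admissible polynomial $p_l = p_{\phi_k}(x_l/\tau,\cdot)$. Therefore
\[
|p_l(D)(\chi_l z)| \lesssim 1_{B(x_l,\tau^{1/2})}
\Big(|P_kz| + \tau^{-1/2}\sum_{|\alpha|\leq m}|\d^\alpha z|\Big).
\]
Since $q \geq 2$, Proposition~\ref{pconst} and \eqref{l2rho} yield
\[
[b]^{2/\kappa}\|z\|_{L^q}^2 \lesssim
\sum_l [b]^{2/\kappa}\|\chi_l z\|_{L^q}^2 \lesssim
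\sum_l \|\rho\, p_l(D)(\chi_lz)\|_{L^2}^2
\lesssim \|\rho\, P_kz\|_{L^2}^2 . \qedhere
\]
\end{proof}

\section{Application to unique continuation}\label{ucp}

In this section we prove Theorem~\ref{tmain}. We argue by contradiction
and assume that $0 \in \supp u$. Decreasing $R$, we may suppose that the
hypotheses hold in $B(0,2R)$, and we extend the $V_j$ by zero. We may
also suppose that the $r_j$ are finite and that $s<\min\{2,r_1,\dots,r_m\}$.

Choose $\chi \in C_0^\infty(B(0,R/2))$ equal to $1$ in $B(0,R/4)$, and
set $v(x) = (\chi u)(x/\tau)$. Then
\[
|P^\tau v| \leq \sum_j \tau^{-j}V_j(x/\tau)|\nabla^{m-j}v| + g,
\qquad g = 1_{|x|\geq R\tau/4}\,|P^\tau v| .
\]
We measure all quantities on unit balls:
\begin{gather*}
U(x) = \|v\|_{W^{m,s}(B(x,1))}, \qquad G(x) = \|g\|_{L^s(B(x,1))},\\
w(x) = \sum_j \tau^{-j}\|V_j(\cdot/\tau)\|_{L^{r_j}(B(x,1))}.
\end{gather*}
These functions are bounded and compactly supported. As $jr_j\geq n$,
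the inequalities of H\"older and Sobolev give
\begin{equation}\label{loc}
\|P^\tau v\|_{L^s(B(x,1))} \lesssim w(x)U(x)+G(x).
\end{equation}
The $L^2$ Carleman estimate disposes of the region where
$w \ll \tau^{-1/2}$. What is left of the potentials is
\[
w_\theta = w\, 1_{\{w>\theta\tau^{-1/2}\}}, \qquad \theta>0 .
\]
The exponents \eqref{rj} are exactly those for which this is small in
$L^\kappa$.

\begin{lemma}\label{small}
As $\tau \to \infty$ we have $\|w\|_{L^\infty}\to0$, and
$\|w_\theta\|_{L^\kappa}\to 0$ for each fixed $\theta$.
\end{lemma}

\begin{lemma}\label{absorb}
There are $\e,\theta \in (0,1)$ so that for large $\tau$, uniformly in
$|k|\leq\e$, $|b_i|\leq\e$ and $x_*$,
\[
[b]^{1/\kappa}\|e^{\Phi_k}U\|_{L^q}
\lesssim \|\rho\, e^{\Phi_k}w_\theta U\|_{L^2}.
\]
\end{lemma}

We also need the following result of Wolff~\cite[Lemma 1]{Wo}, which is
restated in \cite[Lemma 2.1]{CET}. By $\lambda E$ we denote the dilate of
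a convex body $E$ about its barycenter.

\begin{lemma}[Wolff]\label{wolff}
Let $\mu \neq 0$ be a positive compactly supported measure in $\R^n$ with
bounded density, let $d\mu_k = e^{2k\cdot x}d\mu$, and let $\e>0$. Then
there are points $k_l$ with $|k_l|\leq\e$ and pairwise disjoint convex
bodies $E_l$ so that
\begin{gather}
\mu_{k_l}\big(\R^n\setminus(1+T)E_l\big)
\leq \tfrac12 e^{-T/C_n}\mu_{k_l}(\R^n), \qquad T\geq0, \label{tails}\\
\sum_l |E_l|^{-1} \geq C_n^{-1}\e^n, \label{many}
\end{gather}
where $C_n$ depends only on $n$.
\end{lemma}

We first deduce the theorem, and then return to the first two lemmas.

\begin{proof}[Proof of Theorem~\ref{tmain}]
We apply Lemma~\ref{wolff} to the measure with density
\[
1_{B(0,1)} * (e^{\Phi_0}w_\theta U)^2,
\]
which is nonzero by Lemma~\ref{absorb}. Let $(k,E)$ be one of the pairs
$(k_l,E_l)$, and let $x_*$ be the barycenter of $E$. By John's lemma $E$
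is contained in a rectangular box centered at $x_*$, with half sides
$\ell_1,\dots,\ell_n$ and volume $\lesssim |E|$. Because of the
convolution, a slab of width $\ell$ has $\mu_k$ measure
$\lesssim \ell\,\mu_k(\R^n)$. Since $E$ carries half of the mass, it
follows that $\ell_i \gtrsim 1$.

Let $b_i$ be the vector of length $c_1/\ell_i$ along the $i$-th axis of
the box. If $c_1=c_1(n,\e)$ is small then $|b_i|\leq\e$, and
$[b]\gtrsim |E|^{-1}$. On $(1+T)E$ we have $\rho^2 \lesssim e^{2c_1T}$.
Hence, again for small $c_1$, \eqref{tails} gives
\[
\|\rho\, e^{\Phi_k}w_\theta U\|_{L^2}^2 \lesssim \int\rho^2\, d\mu_k
\lesssim \mu_k(\R^n) \leq 2\mu_k(E).
\]
On the other hand, by H\"older's inequality and $\kappa>2$,
\begin{align*}
\mu_k(E) &\lesssim \int (e^{\Phi_k}w_\theta U)^2(y)\,|E\cap B(y,1)|\,dy \\
&\lesssim \|e^{\Phi_k}U\|_{L^q}^2
\Big(\int w_\theta^\kappa(y)\,|E\cap B(y,1)|\,dy\Big)^{2/\kappa}.
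\end{align*}
We insert both bounds in Lemma~\ref{absorb} and cancel
$\|e^{\Phi_k}U\|_{L^q}$, which is finite and nonzero. This yields
\[
|E_l|^{-1} \lesssim \int w_\theta^\kappa(y)\,|E_l\cap B(y,1)|\,dy .
\]
The sets $E_l$ are disjoint. Summing and using \eqref{many}, we obtain a
positive lower bound for $\|w_\theta\|_{L^\kappa}$ which does not depend
on $\tau$. This contradicts Lemma~\ref{small}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{small}]
The $j$-th term in $w(x)$ is equal to
\[
\tau^{n/r_j-j}\|V_j\|_{L^{r_j}(B(x/\tau,1/\tau))},
\]
which tends to zero uniformly since $jr_j \geq n$.

Given $\eta \in (0,1)$, we split each $V_j$ into a bounded function and a
function of $L^{r_j}$ norm at most $\eta$. The bounded parts contribute
$O_\eta(\tau^{-1})$ to $w$. The contributions $w_j$ of the other parts
satisfy
\[
\|w_j\|_{L^{r_j}}+\|w_j\|_{L^\infty} \lesssim \eta\,\tau^{n/r_j-j}.
\]
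If $\tau$ is large, then at each point where $w_\theta \neq 0$ there is a
$j$ with $w \leq 2m\, w_j$. Thus it suffices to bound the integral of
$w_j^\kappa$ over the set $\{2m\,w_j>\theta\tau^{-1/2}\}$. If
$r_j\leq\kappa$ this integral is $O(\eta^\kappa)$. If $r_j>\kappa$ it is
at most
\[
C_\theta\, \tau^{(r_j-\kappa)/2}\int w_j^{r_j}\,dx \lesssim
C_\theta\,\eta^{r_j}\tau^{(r_j-\kappa)/2+n-jr_j} \leq C_\theta\,\eta^{r_j},
\]
by \eqref{rj2}. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{absorb}]
Let $\tilde v$ be a mollification of $v$ on a small scale $\eta<1$. The
interior elliptic estimate in $L^s$ gives
\[
U(x) \lesssim \|P^\tau v\|_{L^s(B(x,2))}+\|\tilde v\|_{L^s(B(x,2))}
+\eta\|\nabla v\|_{L^s(B(x,3))}.
\]
Cover $B(0,3)$ by finitely many balls $B(y,1)$. By \eqref{loc},
\[
U(x) \lesssim \|\tilde v\|_{L^s(B(x,2))}
+\sum_y \Big((\eta+\|w\|_{L^\infty})U(x+y)+G(x+y)\Big).
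\]
The weights $\omega=\rho e^{\Phi_k}$ and $\omega=e^{\Phi_k}$ satisfy
$|\nabla\log\omega|\lesssim1$ in $B(0,2R\tau)$. We fix $\eta$ small and
take $\tau$ large. The translates of $U$ can then be absorbed, and we get
\begin{equation}\label{Uv}
\|\omega U\|_{L^t}\lesssim\|\omega\tilde v\|_{L^t}+\|\omega G\|_{L^t},
\qquad t=2,q .
\end{equation}
The coefficients of $P^\tau$ vary by $O(\tau^{-1})$ on unit balls.
Commuting $P^\tau$ with the mollifier and using \eqref{loc}, we obtain the
pointwise bound
\[
|P^\tau\tilde v| \lesssim (w+\tau^{-1})U+G
\leq (w_\theta+\theta\tau^{-1/2}+\tau^{-1})U+G .
\]
Now we apply Theorem~\ref{tcarl} to $\tilde v$ and use \eqref{Uv}. If
$\theta$ is small and $\tau$ is large, the result is
\begin{multline}\label{almost}
\tau^{-1/2}\|\rho e^{\Phi_k}U\|_{L^2}+[b]^{1/\kappa}\|e^{\Phi_k}U\|_{L^q}\\
\lesssim\|\rho e^{\Phi_k}w_\theta U\|_{L^2}
+\|\rho e^{\Phi_k}G\|_{L^2\cap L^q}.
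\end{multline}

It remains to remove $G$. Let $c_0=\e_0R^2/16$. By \eqref{touch} we have
$\Phi_0\leq-c_0\tau$ on the support of $g$. Also $\phi(0)=0$ and
$0\in\supp u$. Therefore
\[
\|e^{\Phi_0}G\|_{L^2\cap L^q}\lesssim\tau^Ce^{-c_0\tau}, \qquad
\|e^{\Phi_0}U\|_{L^2}\gtrsim\tau^{-C}e^{-c_0\tau/2}.
\]
In $B(0,R\tau)$ the function $\rho e^{k\cdot x}$ varies at most by the
factor $e^{4\e R\tau}$. We choose $\e\leq\e_1$ with $4\e R\leq c_0/4$.
Then the last term in \eqref{almost} is exponentially small compared with
the first one, and can be absorbed.
\end{proof}

\section{Counterexamples}\label{counter}

Theorem~\ref{tsharp} requires two constructions, one for each of the two
exponents. If the second exponent exceeds $n/j$ then
$n/j>4+2(n-2)/m \geq 2n/m$. Thus $j<m/2$, and since $m$ is even it
follows that $m-j\geq3$. Hence it suffices to prove
Propositions~\ref{pflat} and \ref{ppoles} below.

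\subsection{Flat characteristic points}

\begin{prop}\label{pflat}
The conclusion of Theorem~\ref{tsharp} holds with
$P=\d_1^m+\dots+\d_n^m$ if $m-j\geq3$ and
\begin{equation}\label{below}
\Big(j-\frac12\Big)r<(n-2)\Big(1-\frac1m\Big).
\end{equation}
\end{prop}

Write $t=x_1$. As in the examples of Pli\'s~\cite{Pl}, the solution is a
sum of waves whose frequency $\tau$ tends to infinity as $t\to0$, and each
wave is cut off where another one dominates. This forces $\log|u|$ to be
concave in $t$ on average. A wave oscillating in $x_i$ can have such a
profile at no cost, provided its logarithm is convex in $x_i$; this is
the mechanism behind nonuniqueness in the absence of pseudoconvexity,
cf. Alinhac~\cite{Al}. We use periodic profiles in $x_3,\dots,x_n$ which
are convex except at corners. A potential is then needed only where all
these variables are near a corner. Since the characteristic set of $P$ is
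flat of order $m$, the corners can be very sharp.

\begin{proof}
Throughout the proof $\mu\geq\mu_0$ is a large integer and
$\tau=\tau_\mu=2^\mu$. We fix $0<\e<1/16$ so that \eqref{below} remains
true when $\e(r+5n)$ is added to its left hand side.

\smallskip
{\em Step 1: the profile in $t$.} Let
\[
I_\mu=\Big[\frac1{2\mu+1},\frac1{2\mu}\Big], \qquad
J_\mu=\Big[\frac1{2\mu+2},\frac1{2\mu+1}\Big].
\]
Let $F$ be continuous on $(0,\frac12]$, with $F(\frac12)=0$ and with the
following derivative for all $\mu \geq 1$. On $J_\mu$ we take
$F'=4\tau_\mu$. On $I_\mu$ the function $F'$ decreases smoothly from
$8\tau_\mu$ to $\tau_\mu$, is constant on the outer thirds, and satisfies
$|F''|\lesssim\mu^2\tau_\mu$. Then $F\leq-c\tau\mu^{-2}$ near
$I_\mu\cup J_\mu$ for large $\mu$. Let $F_\mu$ and $\Lambda_\mu$ be the
smooth extensions of $F|_{I_\mu}$ and $F|_{J_\mu}$ which are affine
outside these intervals. Since $F'$ jumps upwards at each junction,
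\begin{equation}\label{corner}
F_\mu\leq F-c\tau\dist(t,I_\mu), \qquad
\Lambda_\mu\leq F-c\tau\dist(t,J_\mu),
\end{equation}
as long as the respective distance is at most $2\mu^{-3}$.

\smallskip
{\em Step 2: the profile in $x_3,\dots,x_n$.} For each $\mu$ set
\begin{gather*}
L=\tau^\e,\qquad T=\tau^{-1/2},\qquad a=L\tau,\\
\sigma=\tau^{1-\frac1{2m}}L^{-1},\qquad \ell=\tau^{-\frac1{2m}}L^{-3},
\qquad\dd=\frac1{a\ell}=\frac L\sigma .
\end{gather*}
Thus $aT^2=L$, $LT\leq\ell$, and
\begin{equation}\label{fraction}
\dd/\ell=(a\ell^2)^{-1}=\tau^{-1+\frac1m}L^5 .
\end{equation}
For $y\in\R$ let $z(y)\in[-\ell/2,\ell/2)$ be congruent to $y$ modulo
$\ell$. The function $g_0=az^2/2$ has corners at the points of
$\ell(\Z+\frac12)$, and we denote by $\varrho(y)$ the distance to this
set. Let $0\leq\beta\leq1$ be smooth on the $\dd$ scale, with $\beta=1$
where $\varrho\leq2\dd$ and $\beta=0$ where $\varrho\geq3\dd$. Set
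\[
g=(1-\beta)g_0+\beta\,(a\ell^2/8+L).
\]
As $0\leq a\ell^2/8-g_0\lesssim1$ on the support of $\beta$, the function
$g$ is smooth and
\begin{equation}\label{g}
g\geq g_0+L\beta,\qquad |g^{(k)}|\lesssim\sigma^k\quad(k\geq1).
\end{equation}
The potential will be large only in the set
\[
X_\mu=\{x;\ \varrho(x_l)\leq4\dd\ \text{ for all } l\geq3\}.
\]
Let $0\leq\gamma(x_3,\dots,x_n)\leq1$ be smooth on the $\dd$ scale, equal
to $1$ outside $X_\mu$, and equal to $0$ where $\varrho(x_l)\leq3\dd$ for
all $l\geq3$.

\smallskip
{\em Step 3: the waves.} Fix three distinct roots $\lambda_0$,
$\lambda_1$, $\lambda_2$ of $\lambda^m=-1$. They are not real. For such a
root, $P$ annihilates all holomorphic functions of $t+\lambda x_i$,
$i\geq2$. With $\omega=\omega(\lambda)=\sqrt{-1}\,\bar\lambda/\Im\lambda$
we have
\begin{equation}\label{re}
\Re\big(\omega(t+\lambda z)\big)=t,\qquad
\Re\big(\omega(t+\lambda z)^2\big)=t^2-z^2 .
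\end{equation}
To $J_\mu$ we attach the plane wave
\[
\chi_\mu(t)\exp\big(\Lambda_\mu(0)
+4\tau\,\omega(\lambda_2)(t+\lambda_2x_2)\big).
\]
Here $\chi_\mu$ is smooth on the $\mu^{-3}$ scale, equals $1$ where
$\dist(t,J_\mu)\leq\mu^{-3}/2$, and vanishes where
$\dist(t,J_\mu)\geq\mu^{-3}$. The exponential has modulus $e^{\Lambda_\mu}$.

To $I_\mu$ we attach one layer of waves for each point $s=\nu T$,
$\nu\in\Z$, with $\dist(s,I_\mu)\leq\mu^{-3}$. In this layer we take
$\lambda=\lambda_0$ if $\nu$ is even and $\lambda=\lambda_1$ if $\nu$ is
odd. We write $t'=t-s$ and set
\begin{gather*}
f_\nu(t)=F_\mu(s)+F_\mu'(s)t'-\frac a2t'^2,\qquad
M_\nu=\exp\Big(f_\nu+\sum_{l\geq3}g(x_l)\Big),\\
H(\zeta)=F_\mu(s)+\omega\Big(F_\mu'(s)\zeta-\frac a2\zeta^2\Big).
\end{gather*}
By \eqref{re}, $\Re H(t'+\lambda z(x_i))=f_\nu(t)+g_0(x_i)$. Before
truncation, the layer consists of the $n-1$ functions
\begin{align*}
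v_2&=\exp\Big(F_\mu(s)+\omega F_\mu'(s)(t'+\lambda x_2)-\frac a2t'^2
+\sum_{l\geq3}g(x_l)-L\gamma\Big),\\
v_i&=A_i\exp\Big(H(t'+\lambda z(x_i))+\sum_{l\geq3,\ l\neq i}g(x_l)\Big),
\qquad 3\leq i\leq n,
\end{align*}
considered for $|t'|\leq T$. For the first one, $|v_2|=e^{-L\gamma}M_\nu$
and direct differentiation gives
\begin{equation}\label{v2}
|Pv_2|\lesssim(\tau^{m-1}aT+\tau^{m-2}a+\sigma^m)|v_2|
\lesssim\tau^{m-\frac12}L\,e^{-L\gamma}M_\nu .
\end{equation}

For $i\geq3$ we choose the amplitude $A_i$ so that, away from the corners
in $x_i$,
\begin{equation}\label{vi}
|v_i|\approx e^{g_0(x_i)-g(x_i)}M_\nu,\qquad |Pv_i|\lesssim M_\nu .
\end{equation}
It is a function of $t$, of $z=z(x_i)$ and of the $x_l$ with $l\geq3$,
$l\neq i$. Let $\mathcal S$ be the class of functions of size $O(1)$ on
$\{|t'|\leq T,\ |z|\leq\ell/2\}$ for which each derivative in $t$, $z$,
$x_l$ costs a factor $T^{-1}$, $\ell^{-1}$, $\sigma$ respectively. Since
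$H'=\omega F_\mu'(s)+O(a\ell)$ and $a\ell\ll\tau$, the functions
$H'/\tau$, $\tau/H'$ and $g'(x_l)/\sigma$ belong to $\mathcal S$.
Conjugating $P$ by the exponential in $v_i$ we obtain
\[
(\d_t+H')^m+(\d_z+\lambda H')^m+\sum_l(\d_l+g'(x_l))^m
=m(H')^{m-1}(\d_t+\mathcal R),
\]
where the terms $(H')^m$ have cancelled. The operator $\mathcal R$
consists of four kinds of terms. Acting on $\mathcal S$, the term
$\lambda^{m-1}\d_z$ has size $\ell^{-1}$; multiples of $H''/H'$ have size
$a/\tau\leq\ell^{-1}$; terms with $k\geq2$ derivatives in $(t,z)$ have
size $\tau^{1-k}T^{-k}\leq1$; and the sum over $l$ has size
$\tau^{1-m}\sigma^m=T^{-1}L^{-m}$. Thus $\mathcal R$ maps $\mathcal S$
into $(LT)^{-1}\mathcal S$, and $\mathcal KA=-\int_s^t\mathcal RA\,dt$
maps $\mathcal S$ into $L^{-1}\mathcal S$. We fix an integer $K\geq m/\e$
and set
\[
A_i=\sum_{k=0}^K\mathcal K^k1 .
\]
Then $A_i\in1+L^{-1}\mathcal S$ and
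$(\d_t+\mathcal R)A_i=\mathcal R\mathcal K^K1=O(T^{-1}L^{-K})$. This
proves \eqref{vi}.

Finally we truncate. We multiply all $v_i$ by a cutoff on the $T$ scale
which equals $1$ for $|t'|\leq2T/3$ and is supported in $|t'|<T$. For
$i\geq3$ we also multiply $v_i$ by a cutoff on the $\dd$ scale which
equals $1$ for $\varrho(x_i)\geq2\dd$ and vanishes for
$\varrho(x_i)\leq\dd$. We let $u$ be the sum of all the truncated waves,
including the plane waves, and consider it for $t<1/(2\mu_0+1)$. The sum
is locally finite in $\{t>0\}$. Near $I_\mu\cup J_\mu$ each derivative of
$u$ is bounded by
\[
\tau^C\exp(-c\tau\mu^{-2}+Ca\ell^2+CL).
\]
By \eqref{fraction} this tends to zero. Hence $u$, extended by zero for
$t\leq0$, is smooth.

\smallskip
{\em Step 4: the upper bound for $Pu$.} Let $M(x)$ be the largest modulus
of a truncated wave at $x$. Where $|t'|\leq2T/3$, some wave of the layer
$\nu$ has modulus $\approx M_\nu$. This is $v_i$ if
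$\varrho(x_i)\geq3\dd$ for some $i\geq3$, and $v_2$ otherwise. Since
$|F_\mu''|=o(a)$, we have
\begin{equation}\label{fnu}
f_\nu=F_\mu-\Big(\frac12+o(1)\Big)at'^2 .
\end{equation}
In particular $M\geq e^{F-CL}$, both on $I_\mu$ and on $J_\mu$.

Next we claim that $M_\nu\leq e^{-cL}M$ where $2T/3\leq|t'|\leq T$. If
the point of $T\Z$ nearest to $t$ carries a layer, this follows from
\eqref{fnu} and $aT^2=L$. Otherwise $\dist(t,I_\mu)\geq\mu^{-3}/2$, and
it follows from \eqref{corner}, because
$g\lesssim a\ell^2+L\ll\tau\mu^{-3}$. In particular $M_\nu\lesssim M$ for
all $|t'|\leq T$. By \eqref{g} and \eqref{vi} we then have
$|v_i|\lesssim e^{-L}M$ where $\varrho(x_i)\leq2\dd$. Also, by
\eqref{corner}, $e^{\Lambda_\mu}\leq e^{-L}M$ on the support of
$\chi_\mu'$.

Thus every term in which a derivative falls on a cutoff is
$O(\tau^Ce^{-cL}M)$. Together with \eqref{v2} and \eqref{vi} this shows
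that $|Pu|\lesssim M$, except at those points of $X_\mu$ which lie in a
layer attached to $I_\mu$. There we have
$|Pu|\lesssim\tau^{m-\frac12}LM$.

\smallskip
{\em Step 5: the lower bound for $\nabla^{m-j}u$.} Each wave $v$ has a
type $(i,\lambda)$, the plane waves being of type $(2,\lambda_2)$. Since
$a\ell$, $\sigma$ and $T^{-1}$ are $o(\tau)$, we have
\[
\d^\alpha v=\zeta^\alpha v+o(\tau^{|\alpha|})M,\qquad |\alpha|\leq m,
\]
where $\zeta\in\C^n$ is a multiple of $e_1+\lambda e_i$ with
$|\zeta|\approx\tau$. A given point meets the support of at most one
plane wave and of at most two layers, which are then consecutive. Hence
the waves present at this point have distinct types. Let $(i,\lambda)$ be
the type of the largest one, and let $\lambda'$, $\lambda''$ be the other
two of our three roots. Since $m-j\geq3$, the homogeneous polynomial
\[
Q(\zeta)=\zeta_i^{m-j-2}(\zeta_i-\lambda'\zeta_1)(\zeta_i-\lambda''\zeta_1)
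\]
vanishes at the frequencies of all other types, and has size
$\tau^{m-j}$ at the frequency of the largest wave. Therefore
\[
|\nabla^{m-j}u|\gtrsim|Q(\d)u|\gtrsim\tau^{m-j}M>0 .
\]
It follows that $0\in\supp u$, and that $|Pu|\leq V|\nabla^{m-j}u|$ with
\[
V=C\Big(1+\sum_\mu\tau_\mu^{j-\frac12+\e}\,1_{X_\mu}\Big).
\]
The part of $X_\mu$ in the unit ball has measure $O((\dd/\ell)^{n-2})$. By
\eqref{fraction}, \eqref{below} and the choice of $\e$, the series
converges in $L^r$ of the unit ball.
\end{proof}

\subsection{Below the scale invariant exponent}

For the Laplacian, counterexamples in this range are given in \cite{KN}
and \cite{KT02}. We adapt their idea, which is to smooth out the poles of
a harmonic function.

\begin{prop}\label{ppoles}
The conclusion of Theorem~\ref{tsharp} holds if $r<n/j$, with
$P=\prod_{l=1}^{m/2}\big(\d_1^2+l(\d_2^2+\dots+\d_n^2)\big)$.
\end{prop}

\begin{proof}
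The operator $P$ has simple characteristics in the direction $e_1$, and
it annihilates harmonic functions. It suffices to construct a nonzero
solution with compact support, which we can then translate.

Let $E=c_n|x|^{2-n}$ be the fundamental solution of $\Delta$ and let
$k=m-j$. There is a smooth function $E_1$, equal to $E$ for $|x|\geq1$,
so that $\nabla^kE_1$ vanishes nowhere. This is clear if $k=0$. If
$k\geq1$, take a smooth $E_0$ which equals $E$ for $|x|\geq\frac14$, and
a cutoff $\chi$ in the unit ball which equals $1$ for $|x|\leq\frac12$.
The complex symmetric $k$-tensors form a space of real dimension larger
than $n$. Hence there are arbitrarily small homogeneous polynomials $Q$
of degree $k$ for which $-\nabla^kQ$ is not a value of $\nabla^kE_0$.
Since $\nabla^kE\neq0$, we can take $E_1=E_0+\chi Q$.

For $\mu\geq\mu_0$ consider the shell
$S_\mu=\{1-\frac1\mu<|x|<1-\frac1{\mu+1}\}$. Let $\chi_\mu$ be a radial
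function which increases from $0$ to $1$ within the middle third of
$S_\mu$, and is smooth on the $\mu^{-2}$ scale. Set $h_\mu=2^{-\mu}$ and
$\e_\mu=2^{-\mu^2/4}$. We construct functions $f_\mu$, supported in the
middle third of $S_\mu$, with $\|f_\mu\|_{C^1}\leq\e_\mu$. The first one
is $f_{\mu_0}=\Delta u_0$, where
$u_0=\mu_0^{-7}\e_{\mu_0}(1-\chi_{\mu_0})$. Given $f_\mu$, let
\[
\nu_\mu=\sum_yc_y\dd_y,\qquad c_y=h_\mu^nf_\mu(y),\qquad
v_\mu=E*(\nu_\mu-f_\mu),
\]
where $y$ runs over the points of $h_\mu\Z^n$ with
$|f_\mu(y)|\geq h_\mu\e_\mu$. Comparing an integral with its Riemann sum
we obtain
\begin{equation}\label{riemann}
|\d^\alpha v_\mu|\leq C_\alpha\mu^{C_\alpha}h_\mu\e_\mu
\qquad\text{outside } S_\mu .
\end{equation}
If $\mu_0$ is large then $f_{\mu+1}=-\Delta(\chi_{\mu+1}v_\mu)$ has the
required properties, and moreover
$|\d^\alpha f_{\mu+1}|\leq C_\alpha\e_{\mu+1}$ for all $\alpha$. Now set
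\[
v=u_0+\sum_{\mu\geq\mu_0}(1-\chi_{\mu+1})v_\mu .
\]
Then $v=0$ for $|x|\geq1$, $\Delta v=\sum\nu_\mu$ for $|x|<1$, and
$v(0)\neq0$ by \eqref{riemann}.

Each pole $y$ in $S_\mu$ has mass
$h_\mu^{n+1}\e_\mu\leq|c_y|\leq\e_\mu$. In $B(y,h_\mu/2)$ the function
$v-c_yE(\cdot-y)$ is harmonic, with derivatives bounded by
$C_\alpha h_\mu^{-C_\alpha}\e_\mu$. The same bound holds for $v$ in the
rest of $\bar S_\mu$. Let $\eta_\mu=h_\mu^K$ with $K$ large, and define
$u$ by replacing $c_yE(x-y)$ with
$c_y\eta_\mu^{2-n}E_1((x-y)/\eta_\mu)$ in each ball $B(y,\eta_\mu)$.
Since $\e_\mu$ decays faster than any power of $h_\mu$, we have
$u\in C_0^\infty(\R^n)$. Outside these balls $Pu=0$. In $B(y,\eta_\mu)$
we have, if $K$ is large,
\[
|Pu|\lesssim|c_y|\,\eta_\mu^{2-n-m},\qquad
|\nabla^ku|\gtrsim|c_y|\,\eta_\mu^{2-n-k}.
\]
Thus we can take $V=C\eta_\mu^{-j}$ in these balls and $V=0$ elsewhere.
Then
\[
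\int V^r\,dx\lesssim\sum_\mu h_\mu^{-n}\eta_\mu^{n-jr},
\]
which is finite for large $K$ because $jr<n$.
\end{proof}

\end{document}
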